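\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algspec}[theorem]{Algorithm}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}

\title{Connectivity Preserving Dynamic Compaction and Maintaining Small Cuts in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bring together two algorithmic techniques in order to keep track of the small edge cuts of a graph whose edges are being inserted and deleted.

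The first is connectivity preserving contraction, similar in spirit to the iterative compaction that Kawarabayashi, Li and Reed developed for static problems. It replaces a graph by a short sequence of smaller graphs that retain its connectivity properties. The second is the system of edge levels used in dynamic connectivity, where work is paid for by moving edges into sets of half the size. Using the second, we maintain the first. For every $c$, we keep $O(\log n)$ successive contractions of an $n$-vertex graph, which preserve the cuts of size less than $c$ between chosen vertices, at an amortized cost of $2^{O(c)}\log n$ changes per update.

This gives a deterministic fully dynamic algorithm that tests whether two given vertices are joined by $c$ edge-disjoint paths, and whether the whole graph is $c$-edge-connected, in amortized time $2^{O(c^2)}\log^8 n$ per operation. To our knowledge, polylogarithmic bounds were known only for $c\le 2$, and the best bound for each fixed $c\ge 3$ was $n^{o(1)}$.

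A second compaction procedure, which is randomized, maintains the exact value of a global minimum cut up to $c$ in expected amortized time polynomial in $c$ and $\log n$. It yields a fully dynamic $(1+\varepsilon)$-approximation of the minimum cut with polylogarithmic update time, again improving on $n^{o(1)}$.
\end{abstract}

\section{The Introduction}

This paper combines two algorithmic techniques, connectivity preserving contraction and edge levels, to obtain fast data structures for edge connectivity. We describe the techniques first, then the subroutine obtained from them, and then its applications.

The first technique resembles \emph{iterative compaction}, in which an algorithm shrinks its input repeatedly, until it reaches a graph on which the problem at hand is easy. Bodlaender's algorithm for tree width \cite{bod} is the standard example. Kawarabayashi, Li and Reed \cite{klr} showed that the shrinking can be applied to arbitrary graphs in a way that preserves their connectivity. The connectivity retained in one round then helps with the next. They used this to find two disjoint rooted paths in linear time. Their sequence of graphs is built once, for an input that does not change.

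\paragraph{Levels for dynamic connectivity.}
Holm, de Lichtenberg and Thorup \cite{hlt}, building on work of Henzinger and King \cite{hk}, maintain the components of a changing graph by giving each edge a level. With the numbering we use, the edges of level at most $j$ form components with at most $2^j$ vertices. When a component is cut, edges on its smaller side can be moved down a level, and this pays for examining them. The contractions of these components form a sequence of smaller and smaller graphs, but the sequence says nothing about cuts with several edges.

\subsection{Connectivity properties}

To retain such cuts, we must restrict the sets that we contract. Throughout, $G$ is a simple graph on a fixed set $V$ of $n\ge2$ vertices, $c\ge 2$ is an integer, and $\log$ has base 2. We write $e(A,B)$ for the number of edges between disjoint sets $A$ and $B$, and put $d(A)=e(A,V\setminus A)$. The minimum size of an edge cut separating $s$ from $t$ is $\lambda(s,t)$, and $\lambda(G)$ is its minimum over all pairs.

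We allow up to $2c$ \emph{stubs} to be placed on vertices. A stub should be thought of as half of an edge, and it marks a vertex that we are about to ask about. A \emph{terminal} of $X\subseteq V$ is a stub in $X$, or an edge with exactly one end in $X$, which we regard as located at that end. For $A\subseteq X$, let $\tau_X(A)$ be the number of terminals of $X$ located in $A$, and let $\tau(X)=\tau_X(X)$.

\begin{definition}
A \emph{violation} of $X$ is a partition $(A,B)$ of $X$ with
\[
e(A,B)<\min\{c,\ \tau_X(A),\ \tau_X(B)\}.
\]
The set $X$ is \emph{linked} if it has no violation.
\end{definition}

A cut of size less than $c$ can be moved off a linked set without growing, so linked sets are safe to contract.

\subsection{Our result}

Let $L=\lceil\log n\rceil$. A \emph{hierarchy} is a sequence $\cP_0,\ldots,\cP_L$ of partitions of $V$, each refining the next, such that every part of $\cP_j$ induces a connected subgraph with at most $2^j$ vertices, and $\cP_L$ is the partition into components of $G$. Contracting the parts of each partition gives our sequence of compactions
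\[
G=G/\cP_0,\ G/\cP_1,\ \ldots,\ G/\cP_{L-1}.
\]

The \emph{level} of an edge is the least $j$ such that its ends lie in one part of $\cP_j$. For $1\le j\le L$, let $H_j$ be the multigraph whose \emph{nodes} are the parts of $\cP_{j-1}$ and whose edges are the edges of level $j$. We identify a set of nodes with its union. Thus the components of $H_j$ are the parts of $\cP_j$, and $H_L=G/\cP_{L-1}$. For a set $A$ of nodes, its \emph{volume} $\vol_j(A)$ is the sum of their degrees in $H_j$, and $d_j(A)$ is the number of edges of $H_j$ leaving $A$. A \emph{bond} of a connected graph is a partition into two nonempty connected sides.

We do not ask that the last compaction be small. We ask that its small cuts be local, in terms of a number $q=2^{O(c)}$ that is fixed in Section~\ref{outline}.

\begin{definition}
A hierarchy is \emph{stable} if
\begin{enumerate}
\item[(S1)] every part of $\cP_0,\ldots,\cP_{L-1}$ is linked, and
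\item[(S2)] no component of any $H_j$ has a bond with fewer than $c$ edges whose sides both have volume at least $q$.
\end{enumerate}
\end{definition}

Our main subroutine meets the following specifications.

\begin{algspec}\label{compactor}
\textsc{Dynamic Compactor}\\
\emph{Input:} The edgeless graph on $V$ and an online sequence of $r$ operations, each inserting or deleting an edge or a stub.\\
\emph{Output:} After each operation, a stable hierarchy, represented by the levels of the edges. In total there are $2^{O(c)}r\log n$ changes of level.\\
\emph{Running time:} $2^{O(c^2)}(n+r)\log^8 n$, deterministically.
\end{algspec}

\subsection{Dynamic edge connectivity}

\paragraph{Problem definition.}
In \emph{fully dynamic $c$-edge-connectivity}, we start with the edgeless graph on $V$ and receive edge insertions and deletions, mixed with queries. A \emph{pair query} gives distinct vertices $s,t$ and asks for $\min\{\lambda(s,t),c\}$. A \emph{global query} asks for $\min\{\lambda(G),c\}$. We prove the following.

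\begin{theorem}\label{main}
There is a deterministic algorithm that processes any sequence of $r$ insertions, deletions, pair queries and global queries in total time $2^{O(c^2)}(n+r)\log^8 n$. When the answer to a pair query is less than $c$, it also returns the edges of a minimum cut separating the pair.
\end{theorem}

The exponent of the logarithm does not depend on $c$. For global queries, randomization also removes the exponential dependence on $c$.

\begin{theorem}\label{mincut}
There is a randomized algorithm that maintains $\min\{\lambda(G),c\}$ under insertions and deletions, and whose answers are always correct. On any sequence of $r$ updates chosen independently of its random bits, its expected total time is $(n+r)(c\log n)^{O(1)}$.
\end{theorem}

\begin{corollary}\label{approx}
Let $0<\varepsilon<1$ and let $a>0$ be a constant. On any such sequence we can maintain, in expected total time $(n+r)(\varepsilon^{-1}\log n)^{O(1)}$, a number that after each update lies between $(1-\varepsilon)\lambda(G)$ and $(1+\varepsilon)\lambda(G)$ with probability $1-O(n^{-a})$.
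\end{corollary}

\paragraph{Our algorithm.}
An update can spoil either condition in the definition of stability. When (S1) fails we split a part, which moves a few edges up a level. When (S2) fails we usually contract one side of a small cut, which moves many edges down a level. Both moves may cause further failures. However, a move changes only one partition, and it leaves the terminals of the parts of all the other partitions as they were. The costs at different levels therefore add, and one potential function pays for everything.

\paragraph{Paper structure.}
Section~\ref{preserving} gives the properties of linked sets that we need. Section~\ref{outline} describes and analyses Dynamic Compactor, given a subroutine whose details are in Section~\ref{details}. Section~\ref{queries} proves Theorem~\ref{main}. Section~\ref{mcoutline} outlines the algorithm for Theorem~\ref{mincut} and Corollary~\ref{approx}, and Section~\ref{mcdetails} completes it. We first discuss earlier work.

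\subsection{Previous Work on Dynamic Edge Connectivity}

For $c=1$ and $c=2$, deterministic polylogarithmic amortized bounds are due to Holm, de Lichtenberg and Thorup \cite{hlt}. For $c=3$, Eppstein, Galil, Italiano and Nissenzweig \cite{egin} obtained $O(n^{2/3})$ time per operation. Jin and Sun \cite{js} answered pair queries with $n^{o(1)}$ update and query time for all $c=(\log n)^{o(1)}$. Polylogarithmic time for fixed $c$ was achieved offline, that is, with all operations known in advance, by Chalermsook et al.\ \cite{cdk}. As far as we know, the online problem has remained open for every $c\ge3$.

For the global minimum cut, Thorup and Karger \cite{tk} maintained a constant factor approximation in polylogarithmic time. Thorup \cite{tho} maintained polylogarithmic values exactly, and all values within a factor $1+o(1)$, in $\tilde O(\sqrt n)$ time. De Vos and Christiansen \cite{dvc} improved the dependence on the cut size. Jin, Sun and Thorup \cite{jst} reached $n^{o(1)}$ time for cuts of size $(\log n)^{o(1)}$. El-Hayek, Henzinger and Li obtained $n^{o(1)}$ time for a $(1+o(1))$-approximation \cite{ehl1}, and deterministically for exact cuts of a certain superpolylogarithmic size \cite{ehl2}.

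These subpolynomial algorithms use hierarchies of expander decompositions, in which the overheads of successive levels multiply. Some of them, including those of \cite{js,jst}, have worst-case guarantees. Our bounds are amortized, and we do not improve the worst-case bounds.

Several of our ingredients come from elsewhere. Linked sets, and the exponential bound on how often a set can be split along violations, appear in \cite{cdk}. Korhonen \cite{kor} uses nested well-linked sets for dynamic tree width. Compacting one side of a small cut until the graph cannot be broken further is the method of Kawarabayashi and Thorup \cite{kt}. Our way of reducing the search for such a cut to a minimum cut problem adapts the randomized contractions of Chitnis et al.\ \cite{cch}. Dynamic greedy tree packings, and their use together with sampling, are from \cite{tk,tho}. What is new is the pair of rules and the potential in Section~\ref{outline}, the dynamic cut finder assembled in Section~\ref{details}, and the lazy compaction of Section~\ref{mcdetails}.

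\section{Preserving $c$-Edge-Connectivity}\label{preserving}

The first lemma says that linked sets can be contracted. Let $X\subseteq V$, and let $\Omega_1,\Omega_2$ be disjoint sets of terminals of $X$. For $Y\subseteq X$ put
\[
\cost(Y)=e(Y,X\setminus Y)+|\{\omega\in\Omega_1 \text{ located in } X\setminus Y\}|+|\{\omega\in\Omega_2 \text{ located in } Y\}|.
\]

\begin{lemma}\label{uncross}
If $\cost(Y)<c$ and $Z\subseteq X$ is linked, then one of $Y\cup Z$ and $Y\setminus Z$ has cost at most $\cost(Y)$. Hence, if $X$ is partitioned into linked sets, some union of these sets has cost at most $\cost(Y)$.
\end{lemma}

\begin{proof}
Let $k=e(Z\cap Y,Z\setminus Y)$, so $k<c$. As $Z$ is linked, one of the sets $Z\cap Y$ and $Z\setminus Y$, say $W$, has $\tau_Z(W)\le k$. Move $W$ to the other side of the partition $(Y,X\setminus Y)$. This removes $k$ edges from the cost, and adds at most one for each terminal of $Z$ located in $W$. For the second statement, treat the sets in turn.
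\end{proof}

Next we show that (S1) can be checked locally once (S2) holds.

\begin{definition}
A nonempty set $A$ of nodes of $H_j$ is \emph{small} if $H_j[A]$ is connected, $\vol_j(A)<q$ and $d_j(A)<c$. Let $X$ be the part of $\cP_j$ containing it. The small set $A$ is \emph{rich} if $\tau_X(A)>d_j(A)$. It is a \emph{small violation} if $j<L$ and $(A,X\setminus A)$ is a violation of $X$.
\end{definition}

\begin{lemma}\label{local}
A hierarchy that satisfies (S2) and has no small violation is stable.
\end{lemma}

\begin{proof}
Single vertices are linked. Let $1\le j<L$, assume that the parts of $\cP_{j-1}$ are linked, and suppose that $X\in\cP_j$ has a violation $(A,B)$ with $k$ edges. Let $\Omega_1$ consist of $k+1$ terminals of $X$ in $A$, and $\Omega_2$ of $k+1$ terminals of $X$ in $B$. Then $\cost(A)=k$, so by Lemma~\ref{uncross} some union $Y$ of nodes has cost at most $k$. Write the three terms of $\cost(Y)$ as $k'+a+b$. Then
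\[
\tau_X(Y)\ge k+1-a>k' \qquad\text{and}\qquad \tau_X(X\setminus Y)\ge k+1-b>k'.
\]
So $X$ has a violation whose sides are unions of nodes.

Choose such a violation $(A,B)$ with as few edges as possible. Suppose $H_j[A]$ has several components. Each sends an edge to $B$, as $X$ is connected. Since $\tau_X(A)>e(A,B)$, some component $A'$ has $\tau_X(A')>e(A',B)$, and then $(A',X\setminus A')$ is a violation with fewer edges. So $A$ is connected, and by symmetry so is $B$. By (S2), one of them has volume less than $q$, and is a small violation. This contradiction completes the induction on $j$.
\end{proof}

\section{The Compaction Algorithm}\label{outline}

We use the constants
\[
K=4c,\quad \Lambda=2^{2K+1},\quad \gamma=(K+1)\Lambda,\quad \mu=(K+2)\Lambda,\quad q=16K^2\mu+K.
\]
A \emph{wide cut} at level $j$ is a partition $(A,B)$ of a part of $\cP_j$ into unions of nodes of $H_j$ such that $1\le e(A,B)\le K$ and both sides have volume at least $q$. At level $j$, a set is \emph{light} if it has at most $2^{j-1}$ vertices, and \emph{heavy} otherwise.

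For each $j$ from $1$ to $L$, call an edge \emph{inner}, \emph{middle} or \emph{outer} according as its level is less than, equal to or greater than $j$. A \emph{step} at level $j$ inserts or deletes one edge or stub, or moves one edge between these three classes. An input operation makes one step at each level. Changing the level of an edge by one makes two steps. In Section~\ref{details} we construct the following subroutine.

\begin{algspec}\label{finder}
\textsc{Cut Finder}\\
\emph{Input:} An online sequence of steps and requests. At each request, the levels are those of a hierarchy.\\
\emph{Output:} For each request, one of the following:
\begin{enumerate}
\item[(i)] a small violation,
\item[(ii)] a wide cut, or
\item[(iii)] the correct assertion that (S2) holds and there is no small violation.
\end{enumerate}
In (i) and (ii) it returns the edges of the cut, and the number of vertices and terminals on each side. It can list the middle edges within a side.\\
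\emph{Running time:} $2^{O(c^2)}\log^7 n$ amortized per step, request or listed edge, after initialization in time $2^{O(c^2)}n\log^4 n$.
\end{algspec}

\paragraph{The two moves.}
We adopt the convention that a part which is not connected is at once replaced by its components. Let $(A,B)$ be a partition of $X\in\cP_j$ into unions of nodes.

To \emph{split} $X$, where $j<L$, we replace it by $A$ and $B$ in $\cP_j$. The edges between $A$ and $B$ rise to level $j+1$.

To \emph{contract} $A$, where $A$ is light, we replace the parts of $\cP_{j-1}$ inside $A$ by the single part $A$. The edges of $H_j$ within $A$ fall to level $j-1$.

Each move produces a hierarchy and changes no other levels.

\paragraph{Description of Dynamic Compactor.}
An inserted edge receives the least level $j$ at which its ends share a part. If there is none, it receives level $L$ and we unite two parts of $\cP_L$. A deletion is followed only by the convention above. Neither changes the level of another edge. After each operation we make requests to Cut Finder and apply these rules.
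\begin{enumerate}
\item[(R1)] Given a small violation $A$ in $X$, split $X$ along $(A,X\setminus A)$.
\item[(R2)] Given a wide cut of $X$, check whether it has a light side $A$ with $\tau_X(A)\le K$. If so, contract $A$. Otherwise split $X$ along the cut.
\end{enumerate}
We stop when we receive output (iii). The hierarchy is then stable by Lemma~\ref{local}.

The rules can always be carried out. Every cut has a light side, and a part of $\cP_L$ has at most $2c\le K$ terminals, so (R2) never splits at level $L$. A side of a wide cut contains an edge, since $q>K$. So it has at least two vertices, and (R2) never contracts at level 1.

\paragraph{The potential.}
Define $\varphi$ on the nonnegative integers by
\[
\varphi(0)=0,\qquad \varphi(x+1)-\varphi(x)=2^{\min\{x,\,2K+1\}}.
\]
It is increasing and convex, and hence superadditive. Its increments are at most $\Lambda$, and $\varphi(x)=2^x-1$ for $x\le 2K+2$. The \emph{weight} of a set $X$ at level $j$ is $\varphi(\tau(X))$ if $X$ is light, and $\varphi(\tau(X))+\gamma\tau(X)$ if it is heavy. One more terminal adds at most $\mu$ to the weight. Let $\Psi$ be the total weight of the parts of $\cP_1,\ldots,\cP_{L-1}$, each at its own level, and let
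\[
\Phi=2K\Psi+\sum_{f\in E(G)}\operatorname{level}(f).
\]

\begin{observation}\label{components}
Replacing a part by its components does not increase $\Psi$.
\end{observation}

Indeed, the terminals of the part are divided among the components, $\varphi$ is superadditive, and a part with a heavy component is heavy. We may therefore ignore the convention in the next two proofs.

\begin{lemma}\label{split}
Each split made by (R1) or (R2) decreases $\Phi$ by at least $K$.
\end{lemma}

\begin{proof}
Let $X$ be split into $A$ and $B$, let $k=e(A,B)$ and let $x=\tau(X)$. We have $1\le k\le K$, $\tau(A)=\tau_X(A)+k$ and $\tau(B)=\tau_X(B)+k$. The sum of the levels rises by $k$, so it is enough to show that $\Psi$ falls by at least 1.

Suppose first that $\tau_X(A)$ and $\tau_X(B)$ both exceed $k$. This is always so under (R1). Then $\tau(A)$ and $\tau(B)$ lie between $2k+1$ and $x-1$, and their sum is $x+2k$. By convexity,
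\[
\varphi(\tau(A))+\varphi(\tau(B))\le\varphi(2k+1)+\varphi(x-1)=2^{2k+1}-1+\varphi(x-1)\le\varphi(x)-1,
\]
where the last inequality uses $x-1\ge 2k+1$ and $k\le K$. At most one side is heavy. If one is, then $X$ is heavy and that side has fewer than $x$ terminals. So the terms in $\gamma$ do not increase.

Otherwise we are applying (R2) and, say, $\tau_X(B)\le k$. As $B$ was not contracted, it is heavy. So $X$ is heavy and $A$ is light. As $A$ was not contracted, $\tau_X(A)>K\ge k$. Hence $\tau(B)\le x-1$, and the terms in $\gamma$ fall by at least $\gamma$. Also $\tau(B)\le 2K$ and $\tau(A)\le x+K$, so
\[
\varphi(\tau(A))+\varphi(\tau(B))\le\varphi(x)+K\Lambda+(\Lambda-1)=\varphi(x)+\gamma-1.\qedhere
\]
\end{proof}

\begin{lemma}\label{contract}
A contraction made by (R2) that lowers $h$ edges decreases $\Phi$ by at least $h/2$, and $h/2\ge K$.
\end{lemma}

\begin{proof}
The contracted side $A$ has $\tau(A)\le 2K$, so its weight is at most $2K\mu$. The parts it replaces have nonnegative weight. Moreover $h\ge(q-K)/2=8K^2\mu$. So $\Phi$ changes by at most $4K^2\mu-h\le -h/2$.
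\end{proof}

\paragraph{Running time.}
Initially $\Phi=0$, and it is never negative. An insertion adds a terminal to at most two parts of each partition, so it increases $\Phi$ by at most $L+4KL\mu=2^{O(c)}\log n$. A deletion does not increase $\Phi$, by Observation~\ref{components}. By Lemmas~\ref{split} and~\ref{contract}, the number of moves and the number of level changes during $r$ operations are both $2^{O(c)}r\log n$. The same bound holds for the steps, requests and listed edges of Cut Finder. This proves that Dynamic Compactor meets its specifications, given Cut Finder.

\section{The Compaction Details}\label{details}

We now construct Cut Finder. It has two halves, one for small violations and one for wide cuts. We use the following published results.

\begin{theorem}[\cite{hlt}]\label{hltthm}
A minimum spanning forest of a weighted $n$-vertex graph can be maintained deterministically, starting from the edgeless graph, in $O(\log^4 n)$ amortized time per insertion or deletion. The same bound holds for a structure that tests whether two given vertices are 2-edge-connected.
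\end{theorem}

\begin{theorem}[\cite{cch}, using \cite{nss}]\label{family}
Given integers $1\le a\le b\le N$, one can construct, in time $(a+b)^{O(a)}N\log N$, a family of $(a+b)^{O(a)}\log N$ subsets of $\{1,\ldots,N\}$ with the following property. For all disjoint $F,W\subseteq\{1,\ldots,N\}$ with $|F|\le a$ and $|W|\le b$, some member contains $F$ and is disjoint from $W$.
\end{theorem}

An update changes $O(1)$ edges of a minimum spanning forest. We store forests in Euler tour trees \cite{hk}. These allow us to attach items of various types to vertices. In $O(\log n)$ time we can link or cut, find the least vertex and the size of a tree, count its items of a given type, or list the next such item.

We give the current edges distinct numbers from $\{1,\ldots,N\}$, reusing the numbers of deleted edges. Initially $N=\max\{n,2cq\}$. When the numbers run out, we double $N$ and rebuild Cut Finder by inserting the current edges at their current levels. This affects the total time by a constant factor. Always $\log N=O(c+\log n)$.

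\subsection{Moving around in $H_j$}

Fix a level $j$. We never carry out a contraction explicitly. Instead we keep a spanning forest of the inner edges, whose trees are the nodes, and a spanning forest of the inner and middle edges, whose trees are the parts. The ends of middle edges, the ends of outer edges and the stubs are attached as items. We take the last two types to be the terminals. These definitions agree with the earlier ones in a hierarchy. They also make sense in the middle of a move, when $H_j$ may have loops.

We can now find the degree of a node, count the terminals in a node or a part, and follow an edge of $H_j$, each in $O(\log n)$ time. Given a cut of a part with at most $K$ edges, we can remove these edges temporarily. Every resulting component contains an end of one of them. So we can measure both sides and list their middle edges, as Algorithm~\ref{finder} requires.

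We say that a step on an edge $uv$ \emph{touches} $u$ and $v$, and that a step on a stub touches its vertex. A node or part containing no touched vertex is unchanged by the step, as are the edges and terminals at it.

\subsection{Finding small violations}\label{smallsec}

\begin{lemma}\label{enumerate}
Each node lies in at most $q^c$ small sets, and they can be listed in time $q^{O(c)}\log n$.
\end{lemma}

\begin{proof}
Search from the node, scanning the edge ends at reached nodes one at a time. When an edge leads to an unreached node, either accept that node or refuse the edge. A small set $A$ is reached exactly by the run that refuses the edges leaving $A$. This run makes fewer than $q$ scans and fewer than $c$ refusals. A run is determined by the times of its refusals, so there are at most $q^c$ runs to try.
\end{proof}

We keep all the small sets in a dictionary, naming each node by its least vertex. At a step, we remove the small sets containing a touched vertex, make the step, and then add the small sets that now contain a touched vertex. No other small set is affected. Each rich set is also attached, as an item, to its least vertex.

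\begin{lemma}\label{majority}
For $j<L$, a part $X\in\cP_j$ contains at most $q^{c+1}$ rich sets that are not small violations. Each of them contains more than half of the terminals of $X$.
\end{lemma}

\begin{proof}
Such a set $A$ has $\tau_X(X\set minus A)\le d_j(A)<\tau_X(A)$. So any two of them share a node. A small set has at most $q$ nodes, and Lemma~\ref{enumerate} applies to each.
\end{proof}

Every small violation is rich. So we can \emph{test} whether $X$ contains one by listing at most $q^{c+1}+1$ of its rich sets. Each step at a level $j<L$ puts its touched vertices on a work list for that level. On a request, we repeatedly remove a vertex from a work list and test its part, until we find a small violation or the lists are empty. If we find one, the vertex goes back on the list. Thus every part containing a small violation always contains a listed vertex. The amortized time per step or request is $2^{O(c^2)}\log^4 n$.

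\subsection{Greedy packings}

Let $J$ be a graph on $V$ whose edges have distinct numbers in $\{1,\ldots,N\}$, and in which each edge is declared \emph{hard} or \emph{soft}. We define its \emph{greedy packing} $T_1,\ldots,T_M$ as follows. The \emph{load} $\ell_i(f)$ of a soft edge $f$ is the number of the forests $T_1,\ldots,T_i$ containing it. The forest $T_i$ is the minimum spanning forest for the order that puts the hard edges first, sorted by number, and then the soft edges, sorted by $\ell_{i-1}$ and then by number.

The next lemma is essentially from \cite{tk}. We include a proof because of the hard edges.

\begin{lemma}\label{packing}
After an insertion or deletion in $J$, the greedy packing can be restored with $O(M^2)$ updates to minimum spanning forest structures.
\end{lemma}

\begin{proof}
A deletion reverses an insertion, so consider inserting an edge, and use primes for the new packing. We claim that $\ell'_i(f)\le\ell_i(f)$ for each old soft edge $f$. By induction on $i$, this can fail only if $\ell'_{i-1}(f)=\ell_{i-1}(f)$ and $f\in T'_i\setminus T_i$. As $f\notin T_i$, its ends are joined by a path of edges that precede $f$ in the old order. Their loads have not increased, so they precede $f$ in the new order. Hence $f\notin T'_i$, proving the claim.

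Each $T_i$ has $\rho$ soft edges, where $\rho$ is the number of components of the hard subgraph minus the number of components of $J$. Each $T'_i$ has at least $\rho-1$ old soft edges. So the values $\ell_i(f)$ fall by at most $i$ in total, and at most $i$ old edges change their keys in the structure for $T_{i+1}$. We process the forests in order. The edges whose $\ell_i$ changes are among those whose $\ell_{i-1}$ changed and those that entered or left $T_i$.
\end{proof}

Take $M=4c\lceil\log N\rceil$. For $1\le i\le M$ and $0\le x<M$, call a soft edge $f$ \emph{$(i,x)$-loaded} if $\ell_{i-1}(f)\ge x$. Let $T_{i,x}$ be obtained from $T_i$ by deleting its $(i,x)$-loaded edges. An \emph{alarm} is a tree of some $T_{i,x}$ that contains an end of a deleted edge of $T_i$, and contains at most $K$ ends of $(i,x)$-loaded edges of $J$.

\begin{lemma}\label{alarm}
If $Z$ is an alarm, then between $1$ and $K$ edges of $J$ leave $Z$, and they are all soft. If there is no alarm, then no component of $J$ has a nonempty cut consisting of fewer than $c$ edges, all soft.
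\end{lemma}

\begin{proof}
The $(i,x)$-loaded edges come last in the order defining $T_i$. So the trees of $T_{i,x}$ span the components of the graph of the other edges. This gives the first statement.

Suppose there is no alarm, and restrict attention to one component of $J$. Fix $i$. Let $m_x$ be the number of $(i,x)$-loaded edges, and let $f_x$ be the number of them in $T_i$. If $f_x\ge1$, then each of the $f_x+1$ trees of $T_{i,x}$ has more than $4c$ ends of loaded edges. Hence $f_x\le m_x/(2c)$ for every $x$.

Let $W_i=\sum_f 2^{\ell_i(f)}$, summed over the soft edges. Put $a_0=1$ and $a_x=2^{x-1}$ for $x\ge1$, so that $2^\ell=a_0+\cdots+a_\ell$. Then
\[
W_i-W_{i-1}=\sum_x a_xf_x\le\frac1{2c}\sum_x a_xm_x=\frac{W_{i-1}}{2c}.
\]
Thus $W_M\le Ne^{M/(2c)}\le(2e^2)^{\lceil\log N\rceil}$. Every $T_i$ meets every nonempty cut. So a cut of fewer than $c$ edges, all soft, contains an edge of load at least $M/c$. This would give $W_M\ge16^{\lceil\log N\rceil}$, which is impossible since $2e^2<16$.
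\end{proof}

We store each $T_{i,x}$ in Euler tour trees, with one type of item for the ends of loaded edges and another for the ends of loaded edges of $T_i$. Each of the $O(M^2)$ updates in Lemma~\ref{packing} causes $O(1)$ changes for each $x$, and each change affects $O(1)$ trees. So we can keep a dictionary of all alarms in amortized time $O(M^2\log^4 n+M^3\log n)=c^{O(1)}\log^6 n$ per update of $J$. The edges leaving an alarm are found by listing its loaded edge ends.

\subsection{Finding wide cuts}

Let $\cD$ be the family given by Theorem~\ref{family} for $a=c$ and $b=2cq$. It has $2^{O(c^2)}\log n$ members, which we regard as sets of edges.

Fix a level $j$ and a set $D\in\cD$. A node is \emph{anchored} if its component in $H_j-D$ has volume at least $q$, where volume is still measured in $H_j$. Let $J_{j,D}$ be the graph on $V$ formed by the inner and middle edges. An edge is soft in $J_{j,D}$ if it is a middle edge, belongs to $D$, and has both ends in anchored nodes. All other edges are hard.

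\begin{lemma}\label{wide}
In a hierarchy, every alarm of $J_{j,D}$ is one side of a wide cut at level $j$. If no $J_{j,D}$ has an alarm, then (S2) holds.
\end{lemma}

\begin{proof}
Let $Z$ be an alarm, lying in $X\in\cP_j$. By Lemma~\ref{alarm}, the cut $(Z,X\setminus Z)$ has between 1 and $K$ edges, all soft. So it divides no node, and no component of $H_j-D$. Each side contains an end of a soft edge, and hence has volume at least $q$.

Now suppose that $F$ is the edge set of a bond contradicting (S2) at level $j$. For each end of each edge of $F$, grow a tree of $H_j$ from that end, within its side of the bond, until the nodes of the tree have volume at least $q$. This is possible because the side is connected. Every node has positive degree, so the tree has fewer than $q$ edges. Let $W$ be the set of edges of all these trees. Then $|W|\le 2cq$ and $W\cap F=\emptyset$, so some $D\in\cD$ contains $F$ and avoids $W$. All the edges of $F$ are soft in $J_{j,D}$, so this graph has an alarm by Lemma~\ref{alarm}.
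\end{proof}

\begin{lemma}\label{recourse}
A step at level $j$ causes $O(q)$ insertions and deletions in $J_{j,D}$, where a change between hard and soft counts as one of each. They can be found in time $O(q\log n)$.
\end{lemma}

\begin{proof}
Stubs are irrelevant, so let the step be on the edge $uv$. If another edge changes between hard and soft, then it has an end $z$ whose node is anchored on exactly one of the two occasions, before and after the step. On the other occasion, the component of $H_j-D$ containing $z$ has volume less than $q$. This component contains $u$ or $v$, since otherwise the step would not affect it. There are at most four such components over the two occasions, and at most $4q$ middle edges meet them.

We find these edges by searching from $u$ and $v$, before and after the step, and stopping a search once it has seen volume $q$. A component changes only if it contains $u$ or $v$, so these searches also tell us which nodes become, or cease to be, anchored. It remains to know the status of the other end of each edge found. For this we keep one more spanning forest, of the inner edges and the middle edges outside $D$, in which the volume of a component is a count of items.
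\end{proof}

The extra forest costs $O(\log^4 n)$ amortized time per step for each $D$. Cut Finder maintains the alarms of every $J_{j,D}$. On a request it first looks for a small violation, then for an alarm, and gives output (iii) if it finds neither. This is correct by Lemma~\ref{wide}. A step costs
\[
|\cD|\cdot O(q)\cdot c^{O(1)}\log^6 n=2^{O(c^2)}\log^7 n
\]
amortized time. There are $O(L|\cD|M^2)=2^{O(c^2)}\log^4 n$ forests, each initialized in $O(n)$ time. This completes the construction.

\section{Cuts and Queries}\label{queries}

We now prove Theorem~\ref{main}. We run Dynamic Compactor, with no stubs present between queries.

\subsection{Pair queries}

If $s$ and $t$ are in different components, the answer is 0. Otherwise we place $c$ stubs on each of $s$ and $t$, and let Dynamic Compactor restore stability.

\begin{lemma}
If $\lambda(s,t)<c$, then some small set $A$ of $H_L$ contains exactly one of $s$ and $t$, and has $d(A)=\lambda(s,t)$.
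\end{lemma}

\begin{proof}
Apply Lemma~\ref{uncross} with $X=V$, with the stubs at $s$ as $\Omega_1$ and the stubs at $t$ as $\Omega_2$. The side of a minimum cut containing $s$ has cost $\lambda(s,t)$. So some union of parts of $\cP_{L-1}$ has cost at most $\lambda(s,t)<c$. It must contain $s$ and not $t$. Thus $s$ and $t$ are in different nodes of $H_L$, and a minimum cut of $H_L$ between them has $\lambda(s,t)$ edges. Within their component this cut is a bond, and (S2) shows that one of its sides is small.
\end{proof}

We list the small sets of $H_L$ that contain exactly one of $s$ and $t$, using Lemma~\ref{enumerate}. We return one with the fewest edges leaving it, or the answer $c$ if there is none. Then we remove the stubs. The query costs $4c$ operations of Dynamic Compactor.

\subsection{Global queries}

If $G$ is disconnected, the answer is 0. Otherwise we use the following lemma.

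\begin{lemma}\label{global}
Suppose that $G$ is connected, $\lambda(G)<c$, there are no stubs, and the hierarchy is stable. Then some minimum cut has a side that is either
\begin{enumerate}
\item[(a)] a small set of some $H_j$, or
\item[(b)] of the form $X\setminus A$, where $X\in\cP_j$, $j<L$, and $A\subsetneq X$ is a rich set of $H_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the least $j$ such that some part $X\in\cP_j$ contains a side $Y$ of a minimum cut. If $Y=X$, then $j<L$, and $Y$ is a node of $H_{j+1}$ of degree less than $c$. This is case (a). So we may assume that $j\ge1$ and that $X$ itself is not a side of a minimum cut.

Apply Lemma~\ref{uncross}, with $V$ in the role of its set $X$ and with $\Omega_1=\Omega_2=\emptyset$, to each node $Z\subseteq X$ of $H_j$ in turn. By the choice of $j$, neither side of a minimum cut lies within $Z$. So the cut never becomes trivial, and we may assume that $Y\subsetneq X$ is a union of nodes. Choose such a $Y$ to be maximal. Both sides of a minimum cut are connected, so if $\vol_j(Y)<q$ we are in case (a).

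Otherwise let $A_1,\ldots,A_p$ be the components of $H_j[X\setminus Y]$. Each $(A_i,X\setminus A_i)$ is a bond with fewer than $c$ edges, so each $A_i$ is small by (S2). If $j=L$, then $X=V$ and $p=1$, and $A_1$ gives case (a). If $j<L$, then $X\ne V$, and the maximality of $Y$ gives
\[
d(Y)<d(Y\cup A_i)=d(Y)-d_j(A_i)+\tau_X(A_i).
\]
So each $A_i$ is rich. As $X$ is linked, Lemma~\ref{majority} shows that each contains more than half of the terminals of $X$. Hence $p=1$, which is case (b).
\end{proof}

We keep the candidates in a priority queue, keyed by their cut sizes. A candidate of type (a) has key $d_j(A)+\tau_X(A)$, and we omit it if the key is 0. These candidates are updated with the dictionary of Section~\ref{smallsec}. A candidate of type (b) has key $d_j(A)+\tau_X(X\setminus A)$. When a test finds no small violation in $X$, it has listed all the rich sets of $X$. We then enter their candidates, unless they are already present, and attach them as items to a vertex of $X$. We remove them when a step at level $j$ next touches $X$. There are at most $q^{c+1}$ of them, so this is within our time bound.

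Between operations, every part has been tested since it was last touched. So if $G$ is connected, every key is the size of a nontrivial cut, and all the candidates of Lemma~\ref{global} are present. The answer is the minimum of $c$ and the keys. This proves Theorem~\ref{main}.

\section{The Minimum Cut Procedure}\label{mcoutline}

The proof of Theorem~\ref{mincut} uses a different compaction, which follows a spanning tree and need only preserve the cuts that cross this tree once. We may assume $c\le n$. In this section and the next, $\tilde O$ hides factors polynomial in $c$ and $\log n$.

Let $T$ be a maximal spanning forest of $G$, and let $T[s,t]$ be its path from $s$ to $t$. A non-tree edge $f=uv$ \emph{covers} the edges of the path $T[f]=T[u,v]$. For $p\in E(T)$, let $\cut(p)$ be one plus the number of edges covering $p$. This is the size of the fundamental cut of $p$.

\begin{theorem}[Thorup \cite{tho}]\label{thorup}
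There is a constant $C$ with the following property. If $G$ is connected and has $m\ge2$ edges, then every greedy packing of at least $C\lambda(G)^7\log^3 m$ spanning trees, with all edges soft, contains a tree that has exactly one edge in some minimum cut.
\end{theorem}

So it is enough to provide the following.

\begin{algspec}\label{tracker}
\textsc{Tree Cut Tracker}\\
\emph{Input:} An online sequence of $r$ changes, each inserting or deleting an edge of $G$ or of $T$, chosen independently of the random bits. The changes come in batches, after each of which $T$ is a maximal spanning forest of $G$.\\
\emph{Output:} After each batch that leaves $G$ connected, the minimum of $c$ and the values $\cut(p)$ for $p\in E(T)$.\\
\emph{Running time:} $\tilde O(n+r)$ in expectation.
\end{algspec}

\begin{proof}[Proof of Theorem~\ref{mincut}]
Maintain a greedy packing of $O(c^7\log^3 n)$ forests using Lemma~\ref{packing}, and run Tree Cut Tracker on each forest. An update of $G$ gives each tracker a batch of $\tilde O(1)$ changes. The packing is deterministic, so the batches are independent of the random bits. Return 0 if $G$ is disconnected, and otherwise the least output. Theorem~\ref{thorup} shows that this is correct.
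\end{proof}

\begin{proof}[Proof of Corollary~\ref{approx}]
We use sampling as in \cite{tho}. Karger \cite{kar} proved the following for each constant $b$. If every edge of $G$ is kept independently with probability $\theta\ge 3(b+2)\ln n/(\varepsilon^2\lambda(G))$, then with probability $1-O(n^{-b})$ every cut retains between $(1-\varepsilon)\theta$ and $(1+\varepsilon)\theta$ times its size.

Let $b=a+1$, $\kappa=\lceil3(b+2)\varepsilon^{-2}\ln n\rceil$ and $c=4\kappa$. For $0\le i\le L$, run the algorithm of Theorem~\ref{mincut} on a graph $G_i$ that keeps each edge with probability $2^{-i}$. Return $2^i\lambda(G_i)$ for the least $i$ with $\lambda(G_i)<c$, or 0 if there is no such $i$. If $\lambda(G)<c$, the answer is exact. Otherwise let $i^*$ be the largest index with $2^{-i^*}\lambda(G)\ge\kappa$. With probability $1-O(n^{-a})$, Karger's conclusion holds for all $i\le i^*$. Then $\lambda(G_{i^*})<2\kappa(1+\varepsilon)<c$, so the chosen index is at most $i^*$ and the answer is accurate.
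\end{proof}

\subsection{Top trees}

A top tree is an iterative compaction of a tree. Up to two vertices of each tree of $T$ are \emph{exposed}. A \emph{boundary vertex} of a subtree $Y$ is a vertex of $Y$ that is exposed or meets an edge of $T$ outside $Y$. Its other vertices are \emph{internal}. A \emph{cluster} is a subtree with at least one edge and at most two boundary vertices. Its \emph{spine} $\pi(Y)$ is the path between its boundary vertices, and has no edges if there are fewer than two.

A \emph{top tree} is a binary tree of clusters, whose leaves are the single edges and whose root is a whole tree of $T$. Every cluster $Y$ that is not a leaf is the union of its two children, which share exactly one vertex $m(Y)$. The spine of a child either lies in $\pi(Y)$ or shares no edge with it, and every edge of $\pi(Y)$ is on the spine of a child.

\begin{theorem}[\cite{ahlt}]\label{toptree}
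Top trees of height $O(\log n)$ can be maintained deterministically in $O(\log n)$ time per link, cut, or change of the exposed vertices. Each of these operations destroys and creates $O(\log n)$ clusters. The edges, boundary vertices and children of a cluster do not change during its life.
\end{theorem}

Whenever an edge $uv$ of $G$ is inserted or deleted, we expose $u$ and then $v$ as part of that change. This has the following effect.

\begin{observation}\label{frozen}
During the life of a cluster, the edges of $G$ and of $T$ at its internal vertices do not change.
\end{observation}

\subsection{Reducing to paths}

A \emph{path query} gives vertices $s,t$ of one tree, between batches. It asks for the minimum of $c$ and the values $\cut(p)$ for $p\in T[s,t]$. Section~\ref{mcdetails} answers path queries in $\tilde O(1)$ expected amortized time per change or query. We explain here why this suffices.

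Keep a separate top tree for $T$. Store with each cluster $Y$ the minimum of $c$ and the values $\cut(p)$ over the edges $p$ of $Y$ that are not on $\pi(Y)$. For such an edge, one side of its fundamental cut consists of internal vertices of $Y$. So by Observation~\ref{frozen} the stored value stays correct while $Y$ lives.

After a batch, compute the values of the new clusters from the leaves upwards. A leaf needs at most one path query. Any other cluster needs the values of its children, and a path query for each child whose spine is not contained in $\pi(Y)$. The output is obtained from the value of the root and one path query on its spine. In all, we make $O(\log n)$ path queries per change.

\section{Minimum Cut: The Details}\label{mcdetails}

Give each edge of $G$, when it is inserted, a uniformly random colour from $\{1,\ldots,c\}$. For each colour, let $U$ be the union of $T$ and the edges of that colour. If $\cut(p)<c$, then some colour is missing from the edges covering $p$, so $p$ is a bridge of the corresponding $U$. We may therefore fix a colour, and find the minimum of $c$ and the values $\cut(p)$ over the \emph{bridges of $U$} on $T[s,t]$. We repeat this for each colour.

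We need two tools, both from Theorem~\ref{hltthm}. First, $T[x,y]$ contains a bridge of $U$ precisely if $x$ and $y$ are not 2-edge-connected in $U$. So binary search along a path finds the nearest bridge in either direction in $\tilde O(1)$ amortized time. Second, we can list the edges covering $p$ in $\tilde O(\cut(p))$ amortized time. To do so, maintain a minimum spanning forest of $G$ in which the edges of $T$ have weight 0 and all others have weight 1. Delete $p$, delete its replacement, and continue until there is no replacement. Then reinsert the deleted edges.

\subsection{Compacting into weights}

We maintain a top tree for $T$, and weights $w(p)$ on the edges of $T$. The weights are kept in a dynamic tree \cite{st}, which supports addition along a path, path minima, and selection of the $i$th edge of a path in $O(\log n)$ amortized time. They are the sum of \emph{records} of two kinds.

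\begin{itemize}
\item An \emph{edge record} for a non-tree edge $f$ adds 1 along $T[f]$. It is attached to the lowest cluster containing $T[f]$. An edge has at most one record at a time.
\item A \emph{path record} for a path $\sigma$ of $T$ that contains no bridge of $U$ adds $c$ along $\sigma$.
\end{itemize}

Thus an edge record replaces an edge by its effect on the cuts of the tree, and a path record has the effect of contracting $\sigma$. Records are created only by queries. A record is removed, and its weight subtracted, just before its cluster is destroyed. An edge record is also removed when its edge is deleted. In particular, no record passes through an edge that is being cut from $T$. A new edge of $T$ has weight 0.

To answer a query we expose $s$ and $t$, and repeat the following.
\begin{enumerate}
\item Find an edge $p$ of minimum weight on $T[s,t]$, called the \emph{pivot}. If $w(p)\ge c-1$, return $c$.
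\item If $p$ is not a bridge of $U$, let $\sigma$ be the maximal subpath of $T[s,t]$ that contains $p$ and no bridge of $U$. Create a path record for $\sigma$. If $\sigma$ lies between two bridges $b,b'$ on $T[s,t]$, attach the record to the lowest cluster containing $b$ and $b'$. Otherwise remove it at the end of this query.
\item If $p$ is a bridge of $U$, list the edges covering it. If they all have records, return $w(p)+1$. Otherwise create the missing records.
\end{enumerate}
Every iteration except the last creates a record.

Since $s$ and $t$ are exposed, a cluster $Y$ that contains an edge of $T[s,t]$ meets this path exactly in $\pi(Y)$. If $Y$ is not a leaf, then $\pi(Y)$ contains the spine of a child, and so contains $m(Y)$.

\begin{lemma}\label{pathrec}
Suppose a path record for $\sigma$ is attached to $Y$. Then throughout the life of $Y$, every edge of $\sigma$ lies on a cycle of $U$. At most one path record is ever attached to $Y$.
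\end{lemma}

\begin{proof}
Let $Z$ be the component of $T-b-b'$ containing $\sigma$. Both $b$ and $b'$ are on $\pi(Y)$, so all the vertices of $Z$ are internal vertices of $Y$. When the record is created, $b$ and $b'$ are bridges of $U$ and are the only edges of $U$ leaving $Z$. So every edge of $\sigma$ lies on a cycle of $U[Z]$. By Observation~\ref{frozen}, $U[Z]$ is the same throughout the life of $Y$, both before and after this moment.

As $b$ and $b'$ lie in different children of $Y$, the path $\sigma$ contains $m(Y)$. Suppose that a later record, for $\sigma'$, is attached to $Y$. Then $\sigma'$ also contains $m(Y)$. By the first paragraph applied to $\sigma'$, it contains neither $b$ nor $b'$, because these were bridges at some time in the life of $Y$. Both paths lie on $\pi(Y)$, so $\sigma'\subseteq\sigma$. But then the pivot that created the later record had weight at least $c$, which is impossible.
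\end{proof}

\paragraph{Correctness.}
The path $T[f]$ of an edge record is unchanged while its cluster lives. By Lemma~\ref{pathrec}, no path record passes through a bridge of $U$. Hence $w(p')+1\le\cut(p')$ for every bridge $p'$. This justifies the answer in step 1. When we return in step 3, we have
\[
\cut(p)=w(p)+1\le w(p')+1\le\cut(p')
\]
for every bridge $p'$ on $T[s,t]$. So the answer is correct for every choice of colours.

\subsection{Counting the records}

Let $K'=\lceil12c\ln n\rceil$. Call a query \emph{good} if, when it is made, every bridge of $U$ is covered by at most $K'$ edges of $G$. The graphs $G$ and $T$ do not depend on the colours. So a query fails to be good with probability at most $n(1-1/c)^{K'}\le n^{-11}$. Any query creates $O(n^2)$ records and takes time $\tilde O(n^4)$, including the later removal of its records. The expected cost of the queries that are not good is therefore $\tilde O(1)$ per query.

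In a good query, each iteration takes $\tilde O(1)$ amortized time. There are at most two temporary path records per query, and Lemma~\ref{pathrec} bounds the other path records. It remains to bound the edge records.

\begin{lemma}
Apart from at most one record for each insertion and each deletion in $G$, good queries attach at most $2K'$ edge records to any cluster during its life.
\end{lemma}

\begin{proof}
Consider a record for $f$ attached to $Y$. Unless $f$ is deleted, the record lasts as long as $Y$ does. If it is removed because $f$ is deleted, we charge it to that deletion.

If $f$ was inserted after $Y$ was created, we charge the record to that insertion. The edges and children of $Y$ never change. So, from the moment of the insertion, $Y$ contained the path of $T$ between the ends of $f$ and was the lowest cluster to do so. Thus the insertion determines $Y$, and is charged at most once.

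The remaining records belong to distinct edges $f$ that are present throughout the life of $Y$. As $G$ is simple, $T[f]$ has at least two edges, so $Y$ is not a leaf. The path $T[f]$ lies in neither child, so it contains $m(Y)$. The pivot $p$ that created the record is on $T[f]$ and on $\pi(Y)$. Hence $f$ covers all of $\pi(Y)$ from $m(Y)$ up to and including $p$.

Divide these records into two groups, according to the side of $m(Y)$ on which their pivots lie. In one group, let $p^*$ be the pivot nearest to $m(Y)$. Every edge $f$ of the group covers $p^*$ throughout the life of $Y$. In particular it did so when $p^*$ was a bridge of $U$ in a good query. So the group has at most $K'$ members.
\end{proof}

By Theorem~\ref{toptree}, each change or query creates $O(\log n)$ clusters. So good queries create $O(c\log^2 n)$ records per change or query, in the amortized sense. Each record is created and removed in $\tilde O(1)$ amortized time. This gives the bound on path queries promised in Section~\ref{mcoutline}, and completes the proofs of Theorem~\ref{mincut} and Corollary~\ref{approx}.

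\end{document}
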